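\documentclass[11pt]{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\sst}{\Delta_n}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Gd}{\mathcal{G}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\EG}{\mathrm{EG}}
\newcommand{\tog}{\mathrm{tog}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}

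\title[Cube-root fluctuations of random sorting networks]{Random sorting networks: cube-root fluctuations via first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sorting network, reduced decomposition, Archimedean limit, KPZ exponent, Young tableau, first passage percolation}

\begin{document}

\begin{abstract}
The permutation matrices of a uniformly random sorting network of $\mathfrak S_n$ are known to fill out ellipses. We determine the size of the fluctuations around these curves. Away from the four points where the ellipse touches the sides of the matrix, the boundary fluctuates on the scale $n^{1/3}$, with matching upper and lower bounds. Moreover, every limit law of the rescaled time at which the boundary passes a given point has Laplace transform between $\frac14e^{\beta^3/3}$ and $e^{\beta^3/3}$ for all $\beta\ge0$. Its upper tail therefore has the same logarithmic asymptotics as that of the GOE Tracy--Widom law.

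The main tool is a new volume preserving correspondence between Poissonized sorting networks and staircase shaped Young tableaux. It turns the motion of the boundary into directed first passage percolation on the entries of the tableau.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Overview}

Place particles $1,\dots,n$ at positions $1,\dots,n$ and let $N=\binom n2$. A \emph{sorting network} of $\mathfrak S_n$ is a word $(s_1,\dots,s_N)$ in the letters $1,\dots,n-1$ such that exchanging the particles at positions $s_k$ and $s_k+1$, for $k=1,\dots,N$ in turn, reverses their order. Every two particles are then exchanged exactly once. A \emph{random sorting network} is one sampled from the uniform measure.

Angel, Holroyd, Romik and Vir\'ag \cite{AHRV} conjectured that the particles of a large random sorting network follow sine curves, and that the permutation matrix after $tN$ swaps fills out an ellipse. Dauvergne and Vir\'ag \cite{DV} showed that the limiting support lies inside this ellipse. Dauvergne \cite{D} then proved the conjectures, including the convergence of the support in the Hausdorff distance. The resulting picture is called the \emph{Archimedean limit}; see also the survey \cite{BFW}.

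These theorems are laws of large numbers. For random Young diagrams and random tilings one knows much more: the boundary of the limit shape fluctuates with the Kardar--Parisi--Zhang exponent $1/3$, and the fluctuations follow laws from random matrix theory \cite{BDJ,Joh}. The same is true of the finishing times of the oriented swap process, a non-uniform sorting network that is tied to last passage percolation \cite{AHR,BCGR,BGR}.

For the uniform measure, random matrix laws have appeared in the local statistics. Gorin and Rahman \cite{GR} expressed the first time a given swap occurs through a gap probability of the Gaussian Orthogonal Ensemble (GOE); see also \cite{ADHV,GX}. However, to our knowledge the order of the fluctuations of the ellipses has not been determined. The difficulty is that the Edelman--Greene bijection \cite{EG}, which converts sorting networks into Young tableaux, displays the first swap times but not the positions of the particles.

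In this article we construct a different correspondence with Young tableaux, in which the boundary of the permutation matrix is visible at all times. We use it to prove that the boundary has fluctuations of exact order $n^{1/3}$. We also find the Laplace transform of the limiting fluctuations up to a factor of $4$.

\subsection{Fluctuations of the Archimedean ellipse}

Let $\pos_k(r)$ be the position of particle $r$ after $k$ swaps. The \emph{front} of the first $x$ particles and its \emph{passage times} are
\[
M_x(k)=\max_{r\le x}\,\pos_k(r),\qquad K(x,y)=\min\{k: M_x(k)>y\},\qquad 1\le x\le y\le n-1.
\]
The graph of $x\mapsto M_x(k)$ is the staircase that bounds the permutation matrix $\{(r,\pos_k(r))\}$ from the upper left. Since particles cross only once, the front never retreats, and it advances exactly when a swap occurs at its position. Thus $K(x,x)$ is the first swap time studied in \cite{GR}, and $K(x,y)$ is the time of the first letter $y$ after $K(x,y-1)$.

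For $x\in[0,n]$ define the angle
\[
\vt(x)=\arccos\left(1-2x/n\right)\in[0,\pi].
\]
The points where the ellipse at time $tN$ touches the sides of the matrix cut it into four arcs. The symmetries $(s_k)\mapsto(n-s_k)$ and $(s_k)\mapsto(s_{N+1-k})$ of the uniform measure reduce the study of all four to that of the arc $\vt(y)-\vt(x)=\pi t$. This is the arc traced by the front. For $x<y$ set
\[
\mathfrak m(x,y)=\frac{\vt(y)-\vt(x)}{\pi},\qquad
\mathfrak s(x,y)=\left(\frac{\cot\vt(x)-\cot\vt(y)}{3\pi}\right)^{1/3},
\]
and define the random variable $\chi_n(x,y)$ by
\begin{equation}\label{eqn:chi}
\frac{K(x,y)}{N}=\mathfrak m(x,y)-\frac{\mathfrak s(x,y)}{n^{2/3}}\,\chi_n(x,y).
\end{equation}
We call integers $(x,y)$ an \emph{$\eps$-bulk pair} if $x$, $y-x$ and $n-y$ are all at least $\eps n$. Our main result is the following.

\begin{thm}[Cube-root fluctuations]\label{thm:main}
Fix $\eps>0$ and consider a random sorting network of $\mathfrak S_n$.

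I) There are $c,C>0$, depending only on $\eps$, such that for every $\eps$-bulk pair and every $v\ge0$,
\[
\pr{|\chi_n(x,y)|\ge v}\le Ce^{-cv}+Ce^{-n^c}.
\]

II) Let $\chi$ be any limit in distribution of $\chi_n(x_n,y_n)$ along a sequence of $\eps$-bulk pairs with $n\to\infty$. Then
\begin{equation}\label{eqn:laplace}
\frac14\,e^{\beta^3/3}\le \E{e^{\beta\chi}}\le e^{\beta^3/3}\qquad\text{for every }\beta\ge0.
\end{equation}
In particular, $\chi$ is not constant, and
\begin{equation}\label{eqn:tail}
\log\pr{\chi>v}=-\Big(\frac23+o(1)\Big)v^{3/2}\qquad\text{as }v\to\infty.
\end{equation}
\end{thm}

At a fixed time the theorem reads as follows.

\begin{cor}[Width of the boundary]\label{cor:front}
Fix $\eps>0$. Consider $x$ and $k$ such that $\vt(x)$, $\pi k/N$ and $\pi-\vt(x)-\pi k/N$ are all at least $\eps$, and let
\[
\overline M_x(k)=\frac n2\Big(1-\cos\big(\vt(x)+\pi k/N\big)\Big)
\]
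be the height of the ellipse above $x$. There are $c,C>0$, depending only on $\eps$, such that for all large $n$,
\[
c\,n^{2/3}\le\Var M_x(k)\le\E{\big(M_x(k)-\overline M_x(k)\big)^2}\le C\,n^{2/3}.
\]
Moreover, with probability at least $1-1/n$, the bound $|M_x(k)-\overline M_x(k)|\le Cn^{1/3}\log n$ holds for all such $x$ and $k$ simultaneously.
\end{cor}

Simulations in \cite{AHRV} suggest that individual particles deviate from their sine curves by about $n^{1/2}$. We do not address that question. The corollary shows that the boundary fluctuates on a much smaller scale.

\smallskip
\paragraph{\textbf{Connection to the Tracy--Widom law}}
The density of the Tracy--Widom law for the largest GOE eigenvalue \cite{TW} is asymptotic to $\frac12\mathrm{Ai}(v)$ as $v\to\infty$. This law therefore satisfies \eqref{eqn:tail}, and its Laplace transform is asymptotic to $\frac12e^{\beta^3/3}$ as $\beta\to\infty$. We conjecture that $\chi_n(x,y)$ converges to it. The family $K(x,y)$ would then lead from the bulk of the GOE at $y=x$ to its edge when $y-x$ is of order $n$. We stress that we prove neither this convergence nor the uniqueness of the limit $\chi$.

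\subsection{First passage percolation in Young tableaux}

We index the cells of the staircase diagram by intervals of integers,
\[
\sst=\{[i,j]:1\le i\le j\le n-1\},
\]
and order them by inclusion. We picture $[i,j]$ in row $i$ and column $j$ of an upper triangular matrix, so cells increase upwards and to the right. The minimal cells $[j,j]$ are the \emph{corners}, and the maximal cell $[1,n-1]$ is the \emph{apex}. A \emph{Poissonized tableau} is an increasing map $T:\sst\to[0,1]$. These maps form a convex polytope, and a \emph{random Poissonized tableau} is a uniform point of it. Up to replacing $T$ by $1-T$, this is the Poissonized staircase shaped tableau of \cite{GR}.

\begin{definition}\label{def:fpp}
Add to $\sst$ the \emph{ground vertices} $o_j=[j+1,j]$, $0\le j\le n-1$, and put $T(o_j)=0$. A \emph{path} is a sequence of vertices joined by right steps $[i,j]\to[i,j+1]$ and down steps $[i,j]\to[i+1,j]$. The \emph{cost} of a path $v_0,\dots,v_m$ is $\frac12\sum_l|T(v_l)-T(v_{l-1})|$. For $x\le y$, the \emph{first passage time} $D(x,y)$ is the least cost of a path from $o_{x-1}$ to $o_y$.
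\end{definition}

The minimum runs over Dyck paths. For instance,
\[
D(x,x)=T[x,x],\qquad D(x,x+1)=\min\big\{T[x,x]+T[x+1,x+1],\;T[x,x+1]\big\}.
\]
To Poissonize a sorting network, let its $k$-th swap occur at time $t_k$, where $t_1<\dots<t_N$ are the order statistics of $N$ independent uniform points of $[0,1]$, independent of the network. Put $\tau(x,y)=t_{K(x,y)}$.

\begin{thm}[The front as first passage percolation]\label{thm:fpp}
For every $n$ and every $1\le x\le n-1$, the passage times $(\tau(x,y))_{x\le y\le n-1}$ of a Poissonized random sorting network have the same joint law as the first passage times $(D(x,y))_{x\le y\le n-1}$ of a random Poissonized tableau.
\end{thm}

For $x=1$ the theorem describes the entire trajectory of the first particle. The identity $\tau(x,x)\overset{law}=T[x,x]$ is the one used in \cite{GR}. For $y>x$ the equality $\tau(x,y)=D(x,y)$ fails under the Edelman--Greene bijection, and we construct another map, depending on $x$, under which it holds.

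\subsection{From first passage percolation to the exponent $1/3$}

We finish the introduction by outlining the proofs. Theorem \ref{thm:fpp} is proved in Section \ref{sec:fpp}. We cut the network along its front, record the two pieces in two tableaux, and move one through the other by the switching procedure of Benkart, Sottile and Stroomer \cite{BSS}. We stop the procedure at an intermediate stage, at which the two tableaux form a shortest path tree.

The costs of the steps in Definition \ref{def:fpp} are strongly dependent. Nevertheless, we show in Section \ref{sec:toggles} that the model has a stationary version, in which the alternating sum $w$ of the entries on two adjacent diagonals of the tableau acts as a boundary weight. A sequence of Bender--Knuth involutions carries $w$ across the tableau, preserves the uniform measure, and increases $w$ by the stationary passage time. This bounds a Laplace transform of $D(x,y)$ from both sides, within a factor of $4$, by a Laplace transform of alternating sums. The use of a stationary model to find the exponent $1/3$ goes back to \cite{CG,BCS}, and our upper bound is modelled on an identity of Rains \cite{Rai}, as used by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. Those works concern independent weights.

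In Section \ref{sec:weights} we compute the Laplace transform of $w$ to third order. The quadratic term is the same on all diagonals and cancels from the comparison. The cubic term survives, and it produces both the exponent and the function $e^{\beta^3/3}$. Section \ref{sec:proof} assembles the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Here we recall two combinatorial theorems and describe the law of a diagonal of a random Poissonized tableau.

\subsection{The Edelman--Greene bijection}

The \emph{outer neighbours} of a cell are the cells directly above it and to its right. Its \emph{inner neighbours} are those directly below it and to its left. An empty cell \emph{slides outward} by repeatedly trading places with the outer neighbour having the smaller entry. It \emph{slides inward} by trading places with the inner neighbour having the larger entry.

A \emph{standard tableau} is an increasing bijection $Q:\sst\to\{1,\dots,N\}$. Its \emph{promotion} $\partial Q$ is obtained by erasing the smallest entry, sliding the empty cell outward to the apex, writing a new largest entry there, and renumbering. The inverse $\partial^{-1}$ erases the entry at the apex and slides inward to a corner. Put $\EG(Q)=(s_1,\dots,s_N)$, where $[s_k,s_k]$ is the corner holding the smallest entry of $\partial^{k-1}Q$.

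\begin{thm}[{\cite{EG}}]\label{thm:EG}
The map $\EG$ is a bijection from standard tableaux onto sorting networks of $\mathfrak S_n$.
\end{thm}

We use two consequences of the definition. Let $\EG(Q)=(s_1,\dots,s_N)$.
\begin{itemize}
\item[(EG1)] $\EG(\partial Q)=(s_2,\dots,s_N,n-s_1)$. Indeed, the right side is a sorting network, and a sorting network is determined by its first $N-1$ letters.
\item[(EG2)] $Q[j,j]$ is the index of the first letter $j$. Indeed, an entry at a corner stays there until it is erased.
\end{itemize}

\subsection{Tableau switching}\label{sec:switching}

A \emph{perforated pair} assigns to each cell of $\sst$ a type, $A$ or $B$, and a real label. The labels are distinct, the labels of $A$-cells increase with respect to inclusion, and the labels of $B$-cells decrease. A \emph{switch} exchanges the type and label of a $B$-cell with those of an outer neighbour of type $A$, provided that the result is again a perforated pair.

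\begin{thm}[{\cite[Section 2]{BSS}}]\label{thm:BSS}
Start from a perforated pair whose $B$-cells form a lower set. Then all maximal sequences of switches end in the same pair, and its $A$-cells form a lower set.
\end{thm}

From any perforated pair, one maximal sequence of switches is the following. Take the $B$-cell with the smallest label, and slide it outward through the $A$-cells until it has no outer neighbour of type $A$. Do the same with the next smallest label, and so on. We call these the \emph{outward slides}. The $B$-cells that have completed their slides always form an upper set, and any other cell strictly containing the moving cell has type $A$. It follows that each step is a switch.

\subsection{Levels of a Poissonized tableau}\label{sec:levels}

\emph{Level} $\ell$ is the diagonal $\{[i,j]:i+j=\ell\}$, where $2\le\ell\le2n-2$. The entries on consecutive levels interlace. For a random Poissonized tableau, the levels less than $\ell$ and those greater than $\ell$ are independent given level $\ell$. The \emph{mirror map} $[i,j]\mapsto[n-j,n-i]$ preserves the uniform measure and exchanges levels $\ell$ and $2n-\ell$.

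Let $\iota\in\{0,1\}$ be the parity of $\ell$. The \emph{atoms} of level $\ell$ are the following points $\lm_i\in[0,1]$, with masses $\alpha_i$:
\begin{itemize}
\item each entry on level $\ell$, with mass $1$;
\item the point $0$ with mass $1/2$, if $\ell$ is odd;
\item the point $1$ with mass $\ell-n$, if $\ell>n$.
\end{itemize}
In all cases the total mass is $\ell/2$. The tableau constraints between levels $\ell-1$ and $\ell$ say that level $\ell-1$ has exactly one entry $\mu_j$ in each gap between consecutive atoms. The \emph{weight} of level $\ell\ge3$ is the alternating sum
\begin{equation}\label{eqn:weight}
w_\ell=\sum_i\lm_i-\sum_j\mu_j,
\end{equation}
in which every atom is counted once.

\begin{lemma}\label{lem:levels}
Consider a random Poissonized tableau.

I) The squares $X_i$ of the entries on level $\ell$ have density proportional to
\[
\prod_{i<j}(X_j-X_i)^2\prod_iX_i^{\iota-1/2}(1-X_i)^{|\ell-n|}.
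\]

II) Given the levels $\ge\ell$, the numbers $\mu_j^2$ are distributed as the roots of $z\mapsto\sum_i\gamma_i/(z-\lm_i^2)$, where the $\gamma_i$ are independent Gamma variables with shapes $\alpha_i$.
\end{lemma}

\begin{proof}
By the Dixon--Anderson formula (\cite{And}, \cite[Section 4.2]{For}), the roots $Y_j$ in part II have density
\begin{equation}\label{eqn:DA}
\frac{\Gamma(\sum_i\alpha_i)}{\prod_i\Gamma(\alpha_i)}\prod_{i<j}|Y_j-Y_i|\prod_{i,j}|Y_j-\lm_i^2|^{\alpha_i-1}\prod_{i<j}|\lm_j^2-\lm_i^2|^{1-\alpha_i-\alpha_j}
\end{equation}
on the set where they interlace with the $\lm_i^2$. We claim that the volume of the fillings of the levels less than $\ell$, given level $\ell$, is proportional to
\[
\prod_{i<j}|X_j-X_i|\prod_iX_i^{\iota/2}(1-X_i)^{(\ell-n)_+}.
\]
This is trivial for $\ell=2$. Suppose it holds for $\ell-1$. After the change of variables $Y_j=\mu_j^2$, the volume for level $\ell-1$ becomes a constant multiple of the first two products in \eqref{eqn:DA}. This proves part II. Since \eqref{eqn:DA} integrates to one, it also proves the claim for $\ell$. Part I follows on multiplying by the volume of the levels greater than $\ell$, which is given by the mirror map.
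\end{proof}

\section{The front as first passage percolation}\label{sec:fpp}

In this section we prove Theorem \ref{thm:fpp}. Fix $x$ and a sorting network with times $0<t_1<\dots<t_N<1$. Write $\tau_j=\tau(x,j)$ for $j\ge x$, and put $\tau_j=0$ for $j<x$. Call a perforated pair \emph{flagged} if its labels are positive and, for every $i$, each $B$-cell in row $i$ has label less than $\tau_{i-1}$. In a flagged pair, rows $1,\dots,x$ consist of $A$-cells.

\subsection{Cutting the network along the front}

\begin{lemma}\label{lem:cut}
There are perforated pairs $P^A$ and $P^B$, with labels $t_1,\dots,t_N$, that have the following properties.
\begin{enumerate}
\item The $A$-cells of $P^A$ form a lower set, and $P^A$ determines the network.
\item For $j\ge x$, the corner $[j,j]$ is an $A$-cell of $P^A$ with label $\tau_j$.
\item The $B$-cells of $P^B$ form a lower set, $P^B$ is flagged, and $P^A$ is obtained from $P^B$ by switches.
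\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bu$ be the subword formed by the letters $j$ that occur before time $\tau_{j-1}$, and let $\bv$ be the complementary subword. By the definition of $\tau_j$, a letter $j$ of $\bv$ has time at least $\tau_j$, with equality for the first one if $j\ge x$. So a letter $j$ of $\bu$ precedes every letter $j'\ge j-1$ of $\bv$. The concatenation $\bu\bv$ is therefore obtained from the network by exchanging commuting letters, and it is a sorting network. By (EG1) so is $\bv\bu^*$, where $\bu^*$ is $\bu$ with each letter $j$ replaced by $n-j$. Let $Q=\EG^{-1}(\bv\bu^*)$.

The cells holding the $|\bv|$ smallest entries of $Q$ are the $A$-cells of $P^A$. We label them by the times of the corresponding letters of $\bv$, so that (2) follows from (EG2). The other cells form an upper set, which we evacuate as follows. Erase the entry at the apex and slide the empty cell inward as far as possible within the upper set. Make the cell where it stops a $B$-cell, label it by the time of the last letter of $\bu$, and remove it from the upper set. Repeat with the remaining letters of $\bu$, from last to first. This defines $P^A$. The slides can be undone, so $P^A$ determines $Q$ and hence the words $\bu$ and $\bv$ with their times. This gives (1).

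Now slide the $B$-cells of $P^A$ inward through the $A$-cells, in decreasing order of their labels. Each stops when it has no inner neighbour of type $A$. Call the result $P^B$. Every step is the inverse of a switch, and the $B$-cells of $P^B$ form a lower set.

It remains to check that $P^B$ is flagged. We claim that $\partial^{-m}Q$ consists of three layers. Its $m$ smallest entries occupy the final cells of the first $m$ sliding $B$-cells. Its next $|\bv|$ entries are arranged as the $A$-labels are after these $m$ slides. Its remaining entries are arranged as in the upper set after $m$ steps of the evacuation. This follows by induction on $m$. Indeed, the empty cell of an inverse promotion chooses the larger inner neighbour, so it first performs the next step of the evacuation, then the next slide through the $A$-cells, and only then enters the lowest layer.

Consequently, if the $m$-th sliding $B$-cell stops at a corner $[i,i]$, then the smallest entry of $\partial^{-m}Q$ lies there. By (EG1), the $m$-th letter of $\bu$ from the end is then $i$, and its time is less than $\tau_{i-1}$. Finally, if row $i$ of $P^B$ contains a $B$-cell, then $[i,i]$ is a $B$-cell and has the largest $B$-label in that row.
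\end{proof}

\subsection{Switching up to the flag}

Starting from $P^B$, perform switches that keep the pair flagged for as long as this is possible. For definiteness, always use the first available switch in some fixed ordering of the pairs of neighbouring cells. Call the result $P$. By Theorem \ref{thm:BSS}, the outward slides transform $P$ into $P^A$. Define two functions on $\sst$ from $P$:
\begin{itemize}
\item $a[i,j]$ is the label of the nearest $A$-cell in column $j$ weakly above $[i,j]$;
\item $b[i,j]$ is the label of the nearest $B$-cell in row $i$ weakly to the left of $[i,j]$, or $\tau_{i-1}$ if there is none.
\end{itemize}

\begin{lemma}\label{lem:monotone}
The function $a$ is weakly increasing on $\sst$, and strictly so along rows. The function $b$ is weakly decreasing.
\end{lemma}

\begin{proof}
Let $[i,j]$ be a $B$-cell. If $[i,j+1]$ is an $A$-cell, exchanging the two gives a flagged perforated pair precisely when
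\begin{itemize}
\item[(H1)] $a[i,j+1]<a[i,j]$, and
\item[(H2)] every $B$-cell below $[i,j+1]$ in its column has label greater than $b[i,j]$.
\end{itemize}
If $[i-1,j]$ is an $A$-cell, the corresponding conditions are
\begin{itemize}
\item[(V1)] $b[i,j]<b[i-1,j]$, and
\item[(V2)] every $A$-cell to the right of $[i,j]$ in its row has label greater than $a[i-1,j]$.
\end{itemize}
Call the $B$-cell $[i,j]$ \emph{H-bad} if $[i,j+1]$ is an $A$-cell and (H1) holds. Call it \emph{V-bad} if $[i-1,j]$ is an $A$-cell and (V1) holds. We show that $P$ has no bad cells.

Suppose $[i,j]$ is V-bad. No further switch is possible, so (V2) fails. Thus the first $A$-cell $[i,j']$ to the right of $[i,j]$ has label less than $a[i-1,j]$. The cell $[i,j'-1]$ has type $B$. The number $a[i,j'-1]$ is the label of an $A$-cell containing $[i-1,j]$, so it is at least $a[i-1,j]$. Hence $[i,j'-1]$ is H-bad, and $j'-1\ge j$.

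Suppose $[i,j]$ is H-bad. Then (H2) fails, so the first $B$-cell $[i',j+1]$ below $[i,j+1]$ has label less than $b[i,j]$. The cell $[i'-1,j+1]$ has type $A$. The number $b[i'-1,j+1]$ is either the label of a $B$-cell contained in $[i,j]$, or it is $\tau_{i'-2}\ge\tau_{i-1}$. In both cases it is at least $b[i,j]$. Hence $[i',j+1]$ is V-bad.

A bad cell would thus produce bad cells in arbitrarily distant columns, which is impossible.

By definition $a$ is monotone along columns. If $[i',j+1]$ is the $A$-cell that defines $a[i,j+1]$, then $a[i,j]\le a[i',j]<a[i',j+1]=a[i,j+1]$, because $[i',j]$ is either an $A$-cell or a $B$-cell that is not H-bad. Similarly, $b$ is monotone along rows. If $b[i,j]$ is the label of the $B$-cell $[i,j']$, then $b[i-1,j]\le b[i-1,j']\le b[i,j']=b[i,j]$. Otherwise $b[i-1,j]\le\tau_{i-2}\le\tau_{i-1}=b[i,j]$.
\end{proof}

\begin{lemma}\label{lem:corner}
For every $j\ge x$ we have $a[j,j]=\tau_j$.
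\end{lemma}

\begin{proof}
Switches move $A$-labels to smaller cells. By Lemma \ref{lem:cut}(2), the label $\tau_j$ therefore lies in an $A$-cell of $P$ containing $[j,j]$. Lemma \ref{lem:monotone} gives $a[j,j]\le\tau_j$.

For the opposite inequality, define a \emph{chain} to be a sequence of $A$-cells
\[
[i_x,x],\ [i_{x+1},x+1],\ \dots,\ [i_j,j],\qquad x=i_x\le i_{x+1}\le\dots\le i_j,
\]
with increasing labels. Every $A$-cell $[i,j]$ of $P$ with $i\ge x$ is the end of a chain. This is clear for $j=x$, and we proceed by induction on $j$, recalling that row $x$ consists of $A$-cells. If $i<j$, we extend a chain ending at the cell that defines $a[i,j-1]$, using $a[i,j-1]<a[i,j]$. If $i=j>x$, the label of this corner is not moved by any switch, so it equals $\tau_j$. As $\tau_j>\tau_{j-1}\ge a[j-1,j-1]$, we extend a chain ending at the cell that defines $a[j-1,j-1]$. In particular, $P$ has a chain that ends in column $j$ with label $a[j,j]$.

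We claim that after each outward slide there is still a chain ending in column $j$, with last label no larger than before. If no cell of the chain lies on the sliding path there is nothing to prove. Otherwise let $[i,k]$ be the leftmost one that does. The moving cell enters $[i,k]$, so this is not a corner and $k>x$.

Suppose it enters from $[i,k-1]$. The preceding cell of the chain is not on the sliding path, so it lies in column $k-1$ above row $i$. Then $[i-1,k-1]$ is an $A$-cell whose label is smaller than that of $[i,k]$, and the slide would have gone up instead. So the moving cell enters from $[i+1,k]$, and the label of $[i,k]$ moves there.

Let $[i,k'],$ with $k'\ge k$, be the last cell of the chain in row $i$. For $k<l\le k'$, the cell $[i+1,l]$ strictly contains $[i+1,k]$ and is contained in the $A$-cell $[i,l]$, so it has type $A$. Neither these cells nor the later cells of the chain lie on the sliding path. Replacing $[i,k],\dots,[i,k']$ by $[i+1,k],\dots,[i+1,k']$ therefore gives a chain after the slide: the first new label is the old label of $[i,k]$, and the last is at most the old label of $[i,k']$. This proves the claim.

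It follows that column $j$ of $P^A$ has an $A$-cell with label at most $a[j,j]$. The smallest $A$-label in that column is $\tau_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fpp}}

Define $T=a-b$. By Lemma \ref{lem:monotone} it is increasing, and $T\le1$. At the corners, $T[j,j]\ge\tau_j-\tau_{j-1}>0$ for $j\ge x$ by Lemma \ref{lem:corner}, and $T[j,j]=a[j,j]>0$ for $j<x$. So $T$ is a Poissonized tableau.

Put $b(o_j)=\tau_j$. The function $b$ vanishes in rows $1,\dots,x$. For cells with $i>x$ and ground vertices with $j\ge x$ we have
\begin{equation}\label{eqn:bellman}
\begin{aligned}
b[i,j]&=\min\big\{b[i,j-1],\;b[i-1,j]+T[i-1,j]-T[i,j]\big\},\\
b(o_j)&=b[j,j]+T[j,j].
\end{aligned}
\end{equation}
Indeed, the first term in the minimum is at least $b[i,j]$, with equality exactly at $A$-cells. The second term is $b[i,j]+a[i-1,j]-a[i,j]\ge b[i,j]$, with equality exactly at $B$-cells. The second line is Lemma \ref{lem:corner}.

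By \eqref{eqn:bellman}, $b(v)$ is the minimum, over paths from $o_{x-1}$ to $v$, of the total decrease of $T$ along the down steps. Along a path between ground vertices the total decrease equals the total increase, and so it equals the cost. Hence
\[
\tau(x,y)=b(o_y)=D(x,y)\qquad\text{for all }y\ge x.
\]

It remains to show that $T$ is uniformly distributed. The recursion \eqref{eqn:bellman} recovers from $T$ the function $b$, the types of the cells, and $a=b+T$. Thus $T$ determines $P$, then $P^A$, and then the network and its times. So our map is injective.

For a fixed word, the construction uses only the relative order of the times. Each entry of $T$ is therefore a fixed integer combination of $t_1,\dots,t_N$. Conversely, following the equality cases in \eqref{eqn:bellman} expresses each $t_k$ as a fixed integer combination of the entries of $T$. Hence the map is linear with determinant $\pm1$ on each simplex $\{t_1<\dots<t_N\}$. By Theorem \ref{thm:EG} these simplices have the same total volume as the polytope of Poissonized tableaux. Their images thus cover the polytope up to a null set, and the uniform measure is carried to the uniform measure.
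\qed

\begin{rem}
For $n=3$ and $x=1$, the entries $(T[1,1],T[2,2],T[1,2])$ are $(t_1,t_2-t_1,t_3)$ for the word $(1,2,1)$, and $(t_2,t_3-t_1,t_3)$ for the word $(2,1,2)$. The two images are the parts into which the plane $T[1,1]+T[2,2]=T[1,2]$ cuts the polytope.
\end{rem}

\section{The Laplace transform of the first passage time}\label{sec:toggles}

This section compares $D(x,y)$ with the weights \eqref{eqn:weight} at finite $n$. The ground vertices $o_{x-1}$ and $o_y$ lie on the levels
\[
p=2x-1\qquad\text{and}\qquad q=2y+1.
\]

\begin{prop}\label{prop:compare}
Let $2\le x\le y\le n-2$ and $\kappa>0$. For a random Poissonized tableau and any event $\Ev$ determined by levels $p-1$ and $q+1$,
\[
\frac14\,\E{e^{\kappa(w_{q+1}-w_q)};\Ev}\le\E{e^{\kappa(w_{q+1}-w_p-D(x,y))};\Ev}\le\E{e^{\kappa(w_{q+1}-w_q)};\Ev}.
\]
\end{prop}

\subsection{Stationary boundary conditions}

Extend $T$ by the value $1$ to all non-empty intervals of integers that are not contained in $[1,n-1]$, and allow paths to use these vertices. This does not change $D(x,y)$. Write $[i,j]$ as $(\ell,h)$, where $\ell=i+j$ is its level and $h=j-i+1\ge0$ is its \emph{height}. Paths then have steps $(\ell,h)\to(\ell+1,h\pm1)$, and the ground is at height $0$. Let $d(v,v')$ be the least cost of a path from $v$ to $v'$, or $\infty$ if there is no path.

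For $v=(\ell,h)$ define the left and right \emph{profiles}
\[
f^{\mp}(v)=\frac12T(v)+\sum_{m\ge1}\big(T(\ell,h+2m)-T(\ell\mp1,h+2m-1)\big).
\]
The sums are finite, and the mirror map exchanges $f^-$ and $f^+$. At a ground vertex,
\begin{equation}\label{eqn:profileground}
f^-(\ell,0)=w_\ell,\qquad f^+(\ell,0)=1-w_{\ell+1}.
\end{equation}

When a level $3\le\ell\le2n-3$ is fixed, we abbreviate $\lm_h=T(\ell-1,h)$, $\mu_h=T(\ell,h)$ and $\nu_h=T(\ell+1,h)$, and set
\[
\underline\mu_h=\max\{\lm_{h-1},\nu_{h-1}\},\qquad\overline\mu_h=\min\{\lm_{h+1},\nu_{h+1}\}.
\]
Given the other levels, the entries $\mu_h$ of the cells of level $\ell$ are independent and uniform on $[\underline\mu_h,\overline\mu_h]$. The \emph{toggle} $\tog_\ell$ replaces $\mu_h$ by $\underline\mu_h+\overline\mu_h-\mu_h$ for every $h\ge1$. Outside $\sst$ all three numbers are $1$, so nothing changes there. Toggles are the piecewise linear Bender--Knuth involutions of \cite{KB}, and they preserve the uniform measure.

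\begin{lemma}\label{lem:burke}
Let $T'=\tog_\ell T$. For every vertex $v'$ on level $\ell+1$,
\[
f^-_{T'}(v')=\min_{v\text{ on level }\ell}\big\{f^-_T(v)+d_T(v,v')\big\}.
\]
\end{lemma}

\begin{proof}
Let $v'=(\ell+1,h)$ and $F_h=\sum_{m\ge0}(\mu_{h+2m+1}-\lm_{h+2m})$. The choice $v=(\ell,h+1)$ gives $F_h+\lm_h-\frac12\nu_h$. If $h\ge1$, the choice $v=(\ell,h-1)$ gives $F_h+\nu_h-\frac12\nu_h$. If $h=0$, then $\lm_0=\nu_0=0$. So in all cases the right side equals
\[
F_h+\min\{\lm_h,\nu_h\}-\tfrac12\nu_h.
\]
Both sides equal $1/2$ for large $h$. On the right side, the value at $h$ minus the value at $h+2$ is
\[
\mu_{h+1}-\lm_h+\min\{\lm_h,\nu_h\}-\overline\mu_{h+1}+\tfrac12(\nu_{h+2}-\nu_h)
=\tfrac12(\nu_h+\nu_{h+2})-\big(\underline\mu_{h+1}+\overline\mu_{h+1}-\mu_{h+1}\big).
\]
By the definitions of $f^-$ and of the toggle, the left side has the same difference.
\end{proof}

The next lemma bounds the advantage of ending a path above the ground. The vector field in its proof is a continuous crystal operator, in the spirit of \cite{BBO}.

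\begin{lemma}\label{lem:gain}
Let $\ell$ be odd. Put $Y_h=f^-(\ell,h)+f^+(\ell,h)$ for even $h\ge0$, and $Y_*=\min_hY_h$. Then, conditionally on all levels other than $\ell$, for all $\kappa,u>0$,
\[
\E{e^{-\kappa Y_*};\,Y_0-Y_*>u}\le e^{-\kappa u}\,\E{e^{-\kappa Y_*}}.
\]
\end{lemma}

\begin{proof}
The free variables are the entries $\mu_2,\mu_4,\dots,\mu_{2k}$ of the cells on level $\ell$, and they are uniform in a box. We have
\begin{equation}\label{eqn:Ydiff}
Y_h-Y_{h+2}=(\mu_{h+2}-\underline\mu_{h+2})-(\overline\mu_h-\mu_h).
\end{equation}
The first bracket vanishes for $h\ge2k$, so the minimum is attained at some $h\le2k$. Divide the box into the convex polytopes $R_h=\{Y_h=Y_*\}$, $h=0,2,\dots,2k$. The derivative $\partial Y_{h'}/\partial\mu_h$ is $2$ for $h'<h$, $1$ for $h'=h$, and $0$ for $h'>h$.

Let $\varphi(z)=e^{\kappa\min\{z,u\}}-1$ and $\Theta=e^{-\kappa Y_*}\varphi(Y_0-Y_*)$. The function $\Theta$ is Lipschitz and non-negative, and it vanishes on $R_0$. For each $h>0$, apply the divergence theorem on $R_h$ to the vector field $\Theta\,\partial/\partial\mu_h$, and add the results.

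The fluxes through a wall between $R_{h'}$ and $R_h$, with $0<h'<h$, cancel, because $Y_{h'}-Y_h$ has derivative $1$ with respect to both $\mu_{h'}$ and $\mu_h$. There is no flux through a wall shared with $R_0$. The outward flux through the face $\mu_h=\overline\mu_h$ is non-negative. On the face $\mu_h=\underline\mu_h$ we have $Y_{h-2}<Y_h$ almost everywhere by \eqref{eqn:Ydiff}, so this face does not contribute. Therefore
\[
0\le\sum_{h>0}\int_{R_h}\frac{\partial\Theta}{\partial\mu_h}
=\int_{\{Y_0>Y_*\}}e^{-\kappa Y_*}\,(\varphi'-\kappa\varphi)(Y_0-Y_*).
\]
Since $\varphi'(z)-\kappa\varphi(z)=\kappa-\kappa e^{\kappa u}\mathbf 1_{\{z>u\}}$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

For $v$ on level $p$ and $v'$ on level $q$, let $Z(v,v')=f^-(v)+d(v,v')+f^+(v')$. Put
\[
Z_{00}=Z(o_{x-1},o_y),\quad Z_{10}=\min_vZ(v,o_y),\quad Z_{01}=\min_{v'}Z(o_{x-1},v'),\quad Z_{11}=\min_{v,v'}Z(v,v').
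\]
By \eqref{eqn:profileground}, $Z_{00}=w_p+D(x,y)+1-w_{q+1}$. An optimal path for $Z_{10}$ starts at least as high as an optimal path for $Z_{01}$, and ends at most as high. So the two paths share a vertex. Exchanging their parts after this vertex gives
\begin{equation}\label{eqn:quadrangle}
Z_{00}+Z_{11}\le Z_{10}+Z_{01}.
\end{equation}

Let $T'=\tog_{q-1}\cdots\tog_{p+1}\tog_pT$. It is uniformly distributed, and it agrees with $T$ on the levels $\le p-1$ and $\ge q$. At the moment level $\ell$ is toggled, levels $\ell$ and $\ell+1$ still carry their original entries. Iterating Lemma \ref{lem:burke} thus gives $f^-_{T'}(v')=\min_v\{f^-_T(v)+d_T(v,v')\}$ for all $v'$ on level $q$, where $v$ ranges over level $p$. With $Y_h$ computed on level $q$ of $T'$, this means that
\begin{equation}\label{eqn:transport}
Z_{10}=Y_0=(w_q+1-w_{q+1})(T'),\qquad Z_{11}=Y_*.
\end{equation}
The event $\Ev$ holds for $T'$ exactly when it holds for $T$. So the proposition is equivalent to
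\[
\tfrac14\,\E{e^{-\kappa Z_{10}};\Ev}\le\E{e^{-\kappa Z_{00}};\Ev}\le\E{e^{-\kappa Z_{10}};\Ev}.
\]
The upper bound is immediate from $Z_{10}\le Z_{00}$.

For the lower bound, assume $\pr{\Ev}>0$ and let $\mathbb Q$ be the probability measure with density proportional to $e^{-\kappa Z_{11}}\mathbf 1_{\Ev}$. Define
\[
U=e^{-\kappa(Z_{10}-Z_{11})},\qquad U'=e^{-\kappa(Z_{01}-Z_{11})},
\]
which take values in $(0,1]$. By \eqref{eqn:transport} and Lemma \ref{lem:gain}, $\mathbb Q[U<r]\le r$ for $r\in[0,1]$. In particular, $\mathbb E_{\mathbb Q}U\ge1/2$. The mirror map gives $\mathbb Q[U'<r]\le r$ as well. Hence
\[
\mathbb E_{\mathbb Q}[UU']=\int_0^1\mathbb E_{\mathbb Q}[U;\,U'\ge r]\,dr\ge\int_0^1(\mathbb E_{\mathbb Q}U-r)_+\,dr=\frac12(\mathbb E_{\mathbb Q}U)^2\ge\frac14\,\mathbb E_{\mathbb Q}U.
\]
Now $e^{-\kappa Z_{10}}=e^{-\kappa Z_{11}}U$, while $e^{-\kappa Z_{00}}\ge e^{-\kappa Z_{11}}UU'$ by \eqref{eqn:quadrangle}. This gives the lower bound.
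\qed

\section{Asymptotics of the weights}\label{sec:weights}

We now compute the Laplace transform of $w_\ell$. First we show that a level is typically close to its limit shape, and then we condition on such a level. Throughout the section $\eps n\le\ell\le(2-\eps)n$, and $n$ is large. The letters $c,C$ denote positive constants that depend on $\eps$ and may change from line to line. We write $\vt_\ell=\vt(\ell/2)$, so that $\cos\vt_\ell=1-\ell/n$ and $\sin\vt_\ell\ge c$.

\subsection{Regular levels}

For the atoms $\lm_i$ of level $\ell$, with masses $\alpha_i$, let
\[
G_\ell(\zeta)=\sum_i\frac{2\alpha_i\zeta}{\zeta^2-\lm_i^2}.
\]
We compare $G_\ell/n$ with
\[
g_\ell(\zeta)=\frac{\sqrt{\zeta^2-\sin^2\vt_\ell}-\zeta\cos\vt_\ell}{\zeta^2-1}=\frac{\sin^2\vt_\ell}{\sqrt{\zeta^2-\sin^2\vt_\ell}+\zeta\cos\vt_\ell},
\]
where the square root is asymptotic to $\zeta$ at infinity. Both functions map the upper half-plane to the lower one.

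Set $u_0=n^{-7/10}$. Let $\Gamma$ be the contour that follows the imaginary axis from $\ii u_0$ to $2\ii$, and then the quarter circle from $2\ii$ to $2$. On $\Gamma$ we have $c\le|g_\ell|\le C$. For $1\le\rho\le5$ define the event
\[
\Reg_\ell(\rho)=\Big\{|G_\ell(\zeta)-ng_\ell(\zeta)|\le\rho\,n^{1/10}/|\zeta|\ \text{ for all }\zeta\in\Gamma\Big\}.
\]
By interlacing, the distribution functions of the atoms of two consecutive levels differ by a bounded amount. Summation by parts gives $|G_\ell-G_{\ell-1}|\le C/|\zeta|$ on $\Gamma$, and clearly $n|g_\ell-g_{\ell-1}|\le C$ there. Hence, for large $n$,
\begin{equation}\label{eqn:adjacent}
\Reg_\ell(\rho)\subset\Reg_{\ell'}(\rho+1)\qquad\text{if }|\ell-\ell'|\le2\text{ and }\rho\le4.
\end{equation}

\begin{lemma}\label{lem:regular}
We have $\pr{\Reg_\ell(1)}\ge1-e^{-cn^{1/10}}$. The mirror map takes $\Reg_\ell(\rho)$ to $\Reg_{2n-\ell}(\rho)$.
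\end{lemma}

\begin{proof}
Let $r=|\ell-n|$. Level $\ell$ has $k=(n-r-\iota)/2$ entries, with squares $X_1,\dots,X_k$. Put
\[
\phi(X)=\frac{2\zeta}{\zeta^2-X},\qquad S=\sum_{i=1}^k\phi(X_i),\qquad H=(\zeta^2-1)S+r\zeta.
\]
Adding the atoms at $0$ and $1$, we find
\begin{equation}\label{eqn:GH}
G_\ell(\zeta)-ng_\ell(\zeta)=\frac{H-n\sqrt{\zeta^2-\sin^2\vt_\ell}}{\zeta^2-1}+\frac{\iota}{\zeta}.
\end{equation}
The right side is invariant under the mirror map, which proves the second assertion.

By Lemma \ref{lem:levels}, the $X_i$ form an orthogonal polynomial ensemble. Let $\Pi$ be its projection kernel. Then $\mathbb E|S-\mathbb ES|^2=\frac12\|[\Pi,\phi]\|_{\mathrm{HS}}^2$. The commutator $[\Pi,X]$ has rank at most two by the Christoffel--Darboux formula, and hence so does $[\Pi,\phi]=\phi\,[\Pi,X]\,\phi/(2\zeta)$. For $\zeta\in\Gamma$ we have $|\phi|\le3/|\zeta|$ on $[0,1]$. Therefore
\begin{equation}\label{eqn:variance}
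\mathbb E|S-\mathbb ES|^2\le36/|\zeta|^2.
\end{equation}
Breuer and Duits \cite[Theorem 3.1]{BD} prove that, for a determinantal process whose kernel is a self-adjoint projection of finite rank, a real linear statistic $\sum f(X_i)$ with variance $V$ deviates from its mean by at least $z$ with probability at most $2\exp(-c\min\{z^2/V,\,z/\|f\|_\infty\})$, where $c$ is universal. Applying this to the real and imaginary parts of $S$ gives
\begin{equation}\label{eqn:concentration}
\pr{|S-\mathbb ES|\ge z/|\zeta|}\le4e^{-cz},\qquad z\ge1.
\end{equation}

To find the mean, integrate by parts in the density of Lemma \ref{lem:levels} along the vector field $\sum_i\frac{X_i(1-X_i)}{\zeta^2-X_i}\frac{\partial}{\partial X_i}$. There are no boundary terms, and the result is
\[
\E{(\zeta^2-1)S^2+2r\zeta S+(2\iota-1)\frac{\zeta^2-1}{\zeta}S}=(n-r-\iota)(n+r+\iota-1).
\]
Since $r^2=n^2\cos^2\vt_\ell$, this identity and \eqref{eqn:variance} give
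\[
(\mathbb EH)^2=n^2(\zeta^2-\sin^2\vt_\ell)+O\Big(\frac{n+|\mathbb EH|}{|\zeta|}\Big),\qquad\zeta\in\Gamma.
\]
On $\Gamma$ we have $|\zeta^2-\sin^2\vt_\ell|\ge c$ and $1/|\zeta|=o(n)$. It follows that $\mathbb EH=\pm n\sqrt{\zeta^2-\sin^2\vt_\ell}+O(1/|\zeta|)$. The sign is constant along $\Gamma$ by continuity, and it is $+$ because $H>0$ at $\zeta=2$.

Finally, $|G_\ell'|+n|g_\ell'|\le Cn^3$ on $\Gamma$. The lemma follows from \eqref{eqn:GH}, \eqref{eqn:concentration} and a union bound over $n^4$ equally spaced points of $\Gamma$.
\end{proof}

\subsection{The conditional Laplace transform}

Define
\begin{equation}\label{eqn:Lambda}
\Lambda_\ell(\theta)=\frac{\vt_\ell}{\pi}\,\theta+\frac{\theta^2}{8n}+\frac{\cot\vt_\ell}{9\pi}\cdot\frac{\theta^3}{n^2}.
\end{equation}

\begin{prop}\label{prop:weights}
Fix $\theta_0>0$. As $n\to\infty$, uniformly in $\ell$, in $|\theta|\le\theta_0n^{2/3}$ and on the event $\Reg_\ell(5)$,
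\begin{align}
\log\E{e^{\theta w_\ell}\,\big|\,\text{levels}\ge\ell}&=\Lambda_\ell(\theta)+o(1),\label{eqn:left}\\
\log\E{e^{\theta w_{\ell+1}}\,\big|\,\text{levels}\le\ell}&=\Lambda_\ell(\theta)+o(1).\label{eqn:right}
\end{align}
\end{prop}

The mirror map takes $w_{\ell+1}$ to $1-w_{2n-\ell}$, and $\theta+\Lambda_{2n-\ell}(-\theta)=\Lambda_\ell(\theta)$. So \eqref{eqn:right} follows from \eqref{eqn:left}, and it suffices to prove the latter. Fix a level $\ell$ satisfying $\Reg_\ell(5)$, drop $\ell$ from the notation $G,g,\vt$, and allow constants to depend on $\theta_0$.

For a positive vector $\gamma$ indexed by the atoms, put
\[
m_\gamma(u)=\sum_i\gamma_i\,\frac{u^2}{u^2+\lm_i^2},\qquad m_\gamma(\infty)=\sum_i\gamma_i.
\]
If $\mu_j^2$ are the roots of $\sum_i\gamma_i/(z-\lm_i^2)$, then
\[
\frac{m_\gamma(\infty)}{m_\gamma(u)}=\frac{\prod_i(1+\lm_i^2/u^2)}{\prod_j(1+\mu_j^2/u^2)}.
\]
This is the Markov--Krein correspondence; see \cite{Ker}. As $\int_0^\infty\log(1+\lm^2/u^2)\,du=\pi\lm$, we obtain
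\[
W(\gamma):=\frac1\pi\int_0^\infty\log\frac{m_\gamma(\infty)}{m_\gamma(u)}\,du=\sum_i\lm_i-\sum_j\mu_j.
\]
By Lemma \ref{lem:levels}, the conditional law of $w_\ell$ is that of $W(\gamma)$ with independent Gamma variables $\gamma_i$ of shapes $\alpha_i$. Let $\psi(z)=z-1-\log z$, and define
\[
J(\gamma)=\sum_i\alpha_i\,\psi(\gamma_i/\alpha_i),\qquad\Xi(\theta)=\sup_\gamma\big\{\theta W(\gamma)-J(\gamma)\big\}.
\]
Proposition \ref{prop:weights} is the combination of the next two lemmas.

\begin{lemma}\label{lem:saddle}
We have $\log\E{e^{\theta W(\gamma)}}=\Xi(\theta)+o(1)$.
\end{lemma}

\begin{proof}
The integrand of $W$ lies between $0$ and $\log(1+u^{-2})$. Let $W_0$ be defined as $W$, but with the integral taken over $u\ge u_0$. Then $|\theta|\,|W-W_0|\le Cn^{-1/30}\log n$ for every $\gamma$, so we may replace $W$ by $W_0$ on both sides.

Since $W_0$ is bounded, $\theta W_0-J$ has a maximizer $\gamma^*$. It satisfies
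\begin{equation}\label{eqn:critical}
\alpha_i/\gamma_i^*=1-\theta\,\partial_iW_0(\gamma^*).
\end{equation}
As $W_0$ is homogeneous of degree $0$, this gives $\sum_i\gamma_i^*=\ell/2$. Hence
\[
\partial_iW_0(\gamma^*)=\frac1\pi\int_{u_0}^\infty\Big(\frac2\ell-\frac{u^2}{(u^2+\lm_i^2)\,m_{\gamma^*}(u)}\Big)du.
\]
For $u\ge1$ the integrand is at most $C/(nu^2)$ in absolute value. For $u_0\le u\le1$, the event $\Reg_\ell(5)$ gives
\begin{equation}\label{eqn:mass}
m_\alpha(u)=\tfrac12u\,|G(\ii u)|\ge cnu.
\end{equation}
Let $R=\max_i\alpha_i/\gamma_i^*\ge1$. Then $m_{\gamma^*}\ge m_\alpha/R$, and so $|\theta\,\partial_iW_0(\gamma^*)|\le CRn^{-1/3}\log n$. Substituting this in \eqref{eqn:critical} shows first that $R\le2$, and then that $\gamma_i^*/\alpha_i\to1$ uniformly in $i$.

Let $\xi_i$ be independent Gamma variables with shapes $\alpha_i$ and mean $1$. The change of variables $\gamma_i=\gamma_i^*\xi_i$, together with \eqref{eqn:critical}, gives
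\[
\E{e^{\theta W_0(\gamma)}}=e^{\theta W_0(\gamma^*)-J(\gamma^*)}\,\E{e^{\theta\Omega}},
\]
where $\Omega=W_0(\gamma^*\xi)-W_0(\gamma^*)-\sum_i\gamma_i^*\,\partial_iW_0(\gamma^*)(\xi_i-1)$. Explicitly,
\[
\Omega=\frac1\pi\int_{u_0}^\infty\big(\psi(\xi_{\omega(u)})-\psi(\xi_{\omega(\infty)})\big)\,du,\qquad
\omega_i(u)=\frac{\gamma_i^*u^2}{(u^2+\lm_i^2)\,m_{\gamma^*}(u)}.
\]
Here $\xi_\omega=\sum_i\omega_i\xi_i$ for a probability vector $\omega$. It remains to show that $\E{e^{\theta\Omega}}\to1$.

Suppose that $\omega_i\le\alpha_i/L$ for all $i$. For $z<L$, convexity of $\psi$ gives
\[
\log\E{e^{z(\xi_\omega-1)}}=\sum_i\alpha_i\,\psi(1-z\omega_i/\alpha_i)\le L\,\psi(1-z/L).
\]
The Chernoff bound then yields $\pr{\psi(\xi_\omega)>v}\le2e^{-Lv}$, and so
\begin{equation}\label{eqn:chernoff}
\E{e^{L\psi(\xi_\omega)/2}}\le3.
\end{equation}
This applies to $\omega(\infty)$ with $L=cn$. By \eqref{eqn:mass} it applies to $\omega(u)$ with $L=cnu$ when $u_0\le u\le1$.

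For $u\ge1$ we have $|\omega_i(u)-\omega_i(\infty)|\le u^{-2}\omega_i(\infty)$. Thus $\omega^\pm=\omega(\infty)\pm u^2(\omega(u)-\omega(\infty))$ are probability vectors, and \eqref{eqn:chernoff} applies to them with $L=cn$. By convexity and non-negativity of $\psi$,
\[
|\psi(\xi_{\omega(u)})-\psi(\xi_{\omega(\infty)})|\le u^{-2}\big(\psi(\xi_{\omega^+})+\psi(\xi_{\omega^-})\big).
\]
In both ranges of $u$, the Cauchy--Schwarz inequality now gives
\[
\E{\exp\big(cn\,u(1+u)\,|\psi(\xi_{\omega(u)})-\psi(\xi_{\omega(\infty)})|\big)}\le3.
\]
The measure $du/(u(1+u))$ on $[u_0,\infty)$ has mass at most $\log n$. By Jensen's inequality, $\E{\exp(cn|\Omega|/\log n)}\le3$. Since $|\theta|\log n=o(n)$, a second application of Jensen's inequality gives $\E{e^{\theta\Omega}}\to1$.
\end{proof}

\begin{lemma}\label{lem:Xi}
We have $\Xi(\theta)=\Lambda_\ell(\theta)+o(1)$.
\end{lemma}

\begin{proof}
Optimizing over multiples of $\gamma$, we may restrict the supremum to $\sum_i\gamma_i=\ell/2$. Such vectors correspond bijectively to the choices of one point $\mu_j$ in each gap between atoms, through
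\[
\gamma_i=\frac\ell2\cdot\frac{\prod_j(\lm_i^2-\mu_j^2)}{\prod_{i'\ne i}(\lm_i^2-\lm_{i'}^2)}.
\]
In these variables the problem separates:
\[
\theta W-J=\theta\sum_i\lm_i+\sum_j\Big(\sum_i\alpha_i\log|\mu_j^2-\lm_i^2|-\theta\mu_j\Big)+\text{const}.
\]
The derivative in $\mu_j$ is $G(\mu_j)-\theta$, and $G$ decreases from $+\infty$ to $-\infty$ on each gap. So the maximizer is given by $G(\mu_j)=\theta$. Moreover, $\Xi(0)=0$ and $\Xi'(\theta)=\sum_i\lm_i-\sum_j\mu_j$.

Thus $\Xi'(\theta)$ is the smallest atom $\lm_{\min}$ plus the measure of the set $\{G<\theta\}$ within the gaps. Between the largest atom and $2$ we have $G\ge\ell/2>|\theta|$. For $0<t<\lm_{\min}$ we have $-G(t)\ge t\,|G(\ii u_0)|/u_0\ge cnt/u_0$, so $G(t)<\theta$ there as soon as $t\ge u_0$. Consequently,
\[
\Xi'(\theta)=\big|\{t\in[0,2]:G(t)<\theta\}\big|+O(u_0)=-\frac1\pi\operatorname{Im}\int_0^2\log\big(G(t+\ii0)-\theta\big)\,dt+O(u_0).
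\]

The integrand is analytic in the upper half-plane and has only logarithmic singularities on the real line. We deform $[0,2]$ to the segment $[0,\ii u_0]$ followed by $\Gamma$. On the segment, $\ell u/2\le|G(\ii u)-\theta|\le\ell/u+|\theta|$, so its contribution is $O(u_0\log n)$. The same estimate of the contribution holds with $ng$ in place of $G$. On $\Gamma$ we have $|ng-\theta|\ge cn$, so replacing $G$ by $ng$ changes the logarithm by at most $Cn^{-9/10}/|\zeta|$. Deforming back, and writing $\eta=\theta/n$, we get
\[
\Xi'(\theta)=\frac1\pi\int_0^2\Big(\arg\frac1{g}-\arg\Big(1-\frac\eta{g}\Big)\Big)(t+\ii0)\,dt+O(u_0\log n).
\]

For $0<t<\sin\vt$,
\[
\frac1{g(t+\ii0)}=\frac{t\cos\vt+\ii\sqrt{\sin^2\vt-t^2}}{\sin^2\vt}.
\]
For $\sin\vt<t\le2$ the function $1/g$ is real and bounded, and it is negative only when $\vt>\pi/2$ and $t<1$. It follows that $\arg(1/g)$ vanishes for $t>1$, and that for $t<1$ it is the measure of the set of $\varphi\in[0,\pi]$ with $\sqrt{1-t^2}\cos\varphi>t\cot\vt$. Regard $t$ as the height and $\varphi$ as the longitude on the unit sphere. The last inequality cuts a lune of angle $\vt$ out of the upper hemisphere. By Archimedes' theorem the area element is $dt\,d\varphi$, and so $\int_0^2\arg(1/g)\,dt=\vt$.

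For the second term, $-\arg(1-\eta/g)=\eta\operatorname{Im}g^{-1}+\frac12\eta^2\operatorname{Im}g^{-2}+O(|\eta|^3)$, and
\[
\int_0^{\sin\vt}\frac{\sqrt{\sin^2\vt-t^2}}{\sin^2\vt}\,dt=\frac\pi4,\qquad
\int_0^{\sin\vt}\frac{t\cos\vt\,\sqrt{\sin^2\vt-t^2}}{\sin^4\vt}\,dt=\frac{\cot\vt}3.
\]
Therefore
\[
\Xi'(\theta)=\frac\vt\pi+\frac\eta4+\frac{\cot\vt}{3\pi}\,\eta^2+O\big(|\eta|^3+u_0\log n\big).
\]
The error is $o(n^{-2/3})$, and integrating from $0$ to $\theta$ proves the lemma.
\end{proof}

\section{Fluctuations of random sorting networks}\label{sec:proof}

\subsection{Exponential moments}

Let $(x,y)$ be an $\eps$-bulk pair, with $p=2x-1$ and $q=2y+1$ as before. Abbreviate $D=D(x,y)$, and similarly $\mathfrak m$ and $\mathfrak s$. Note that $c\le\mathfrak s\le C$. Define
\[
\widetilde\chi_n=\frac{n^{2/3}}{\mathfrak s}\,(\mathfrak m-D),\qquad\Gd=\Reg_p(3)\cap\Reg_q(3).
\]
By Lemma \ref{lem:regular}, $\pr{\Gd^c}\le2e^{-cn^{1/10}}$.

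\begin{prop}\label{prop:moments}
For every fixed $\beta>0$, uniformly over $\eps$-bulk pairs,
\[
\frac14\,e^{\beta^3/3}-o(1)\le\E{e^{\beta\widetilde\chi_n};\Gd}\le e^{\beta^3/3}+o(1).
\]
\end{prop}

\begin{proof}
Let $\kappa=\beta n^{2/3}/\mathfrak s$ and $\Ev_\rho=\Reg_{p-1}(\rho)\cap\Reg_{q+1}(\rho)$. We first show that
\begin{equation}\label{eqn:outer}
\E{e^{\kappa(w_{q+1}-w_q)};\Ev_\rho}=e^{\Lambda_q(\kappa)+\Lambda_q(-\kappa)+o(1)}\qquad\text{for }\rho=2,4.
\end{equation}
By \eqref{eqn:adjacent},
\[
\Reg_{p-1}(1)\cap\Reg_{q-1}(1)\subset\Ev_\rho\subset\Reg_q(5).
\]
For the upper bound, replace $\Ev_\rho$ by $\Reg_q(5)$. Given level $q$, the weights $w_q$ and $w_{q+1}$ are independent, and Proposition \ref{prop:weights} applies to both.

For the lower bound, replace $\Ev_\rho$ by the smaller event. It is determined by the levels $\le q-1$ and has probability $1-o(1)$. Apply \eqref{eqn:right} first with $\ell=q$ and then with $\ell=q-1$. Since $\Lambda_{q-1}(-\kappa)=\Lambda_q(-\kappa)+o(1)$, this proves \eqref{eqn:outer}.

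Next, $D$ and $\Gd$ are determined by levels $p,\dots,q$, and given these levels $w_p$ and $w_{q+1}$ are independent. Proposition \ref{prop:weights} gives
\begin{equation}\label{eqn:middle}
\E{e^{\kappa(w_{q+1}-w_p-D)};\Gd}=e^{\Lambda_q(\kappa)+\Lambda_p(-\kappa)+o(1)}\,\E{e^{-\kappa D};\Gd}.
\end{equation}
We have $\Ev_2\subset\Gd\subset\Ev_4$ by \eqref{eqn:adjacent}. Apply the lower bound of Proposition \ref{prop:compare} with $\Ev_2$ and the upper bound with $\Ev_4$. By \eqref{eqn:outer} and \eqref{eqn:middle},
\[
\frac14-o(1)\le e^{\Lambda_p(-\kappa)-\Lambda_q(-\kappa)}\,\E{e^{-\kappa D};\Gd}\le1+o(1).
\]
Finally, $\vt_p=\vt(x)+O(1/n)$ and $\vt_q=\vt(y)+O(1/n)$. The quadratic terms of \eqref{eqn:Lambda} cancel, and
\[
\Lambda_q(-\kappa)-\Lambda_p(-\kappa)=-\kappa\,\mathfrak m+\frac{\cot\vt(x)-\cot\vt(y)}{9\pi}\cdot\frac{\kappa^3}{n^2}+o(1)=-\kappa\,\mathfrak m+\frac{\beta^3}3+o(1).\qedhere
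\]
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}

We may assume that $n$ is large. Proposition \ref{prop:moments} with $\beta=1$ and Markov's inequality give
\begin{equation}\label{eqn:upper}
\pr{\widetilde\chi_n\ge v}\le2e^{-v}+\pr{\Gd^c}.
\end{equation}

For the other tail we use convexity. By the same proposition, the variable $e^{\widetilde\chi_n}\mathbf 1_{\Gd}$ has mean at least $1/4$ and second moment at most $15$. The Paley--Zygmund inequality gives $\pr{\widetilde\chi_n\ge-\log8}\ge\delta$ for an absolute constant $\delta>0$. By \eqref{eqn:upper} there is also a constant $v_1>0$ with $\pr{\widetilde\chi_n\ge v_1}\le\delta/2$.

On the polytope of Poissonized tableaux the cost of each path is a linear function. Hence $D$ is concave and $\widetilde\chi_n$ is convex. By the Brunn--Minkowski inequality, $F(v)=\pr{\widetilde\chi_n<v}$ is log-concave. Since $F(-\log8)\le1-\delta$ and $F(v_1)\ge1-\delta/2$, it follows that
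\begin{equation}\label{eqn:lower}
F(-v)\le Ce^{-cv}\qquad\text{for all }v\ge0.
\end{equation}

By Theorem \ref{thm:fpp} we can couple the network and the tableau so that $D=t_{K(x,y)}$. The Dvoretzky--Kiefer--Wolfowitz inequality gives
\[
\pr{\max_k|t_k-k/N|>n^{-3/4}}\le2e^{-2Nn^{-3/2}}\le2e^{-c\sqrt n}.
\]
Outside this event, $|\chi_n(x,y)-\widetilde\chi_n|\le Cn^{-1/12}$. Part I now follows from \eqref{eqn:upper} and \eqref{eqn:lower}.

Suppose that $\chi_n\to\chi$ in distribution along a sequence of $\eps$-bulk pairs, and let $\beta>0$. Then $e^{\beta\widetilde\chi_n}\mathbf 1_{\Gd}\to e^{\beta\chi}$ in distribution. These variables are bounded in $L^2$ by Proposition \ref{prop:moments}, applied with $2\beta$. So their expectations converge, which proves \eqref{eqn:laplace}.

Markov's inequality with $\beta=\sqrt v$ gives $\pr{\chi>v}\le e^{-\frac23v^{3/2}}$. For the converse, fix a small $\eta>0$ and tilt the law of $\chi$ by $e^{\beta\chi}$. Using \eqref{eqn:laplace} at $\beta$ and at $(1\pm\eta/4)\beta$, Markov's inequality shows that the tilted probability of the event $|\chi-\beta^2|<\eta\beta^2$ tends to $1$ as $\beta\to\infty$. Hence, for large $\beta$,
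\[
\pr{\chi>(1-\eta)\beta^2}\ge\tfrac18\,e^{\beta^3/3-(1+\eta)\beta^3}.
\]
As $\eta$ is arbitrary, \eqref{eqn:tail} follows.
\qed

\subsection{The boundary at a fixed time: proof of Corollary \ref{cor:front}}

Write $\bar y=\overline M_x(k)$, so that $\vt(\bar y)=\vt(x)+\pi k/N$. There is $\eps'>0$, depending only on $\eps$, such that $(x,y)$ is an $\eps'$-bulk pair for every integer $y$ with $|y-\bar y|\le\eps'n$. For these $y$, \eqref{eqn:chi} gives
\[
\{M_x(k)>y\}=\{K(x,y)\le k\}=\Big\{\chi_n(x,y)\ge\frac{n^{2/3}\,(\vt(y)-\vt(\bar y))}{\pi\,\mathfrak s(x,y)}\Big\}.
\]
The threshold on the right is $n^{-1/3}(y-\bar y)$ times a factor lying between two positive constants. Part I of Theorem \ref{thm:main}, together with monotonicity in $y$ outside this range, yields
\begin{equation}\label{eqn:fronttail}
\pr{|M_x(k)-\bar y|\ge vn^{1/3}}\le Ce^{-cv}+Ce^{-n^c},\qquad v\ge0.
\end{equation}
Since $|M_x(k)-\bar y|\le n$, this gives the bound on the second moment. Taking $v=C\log n$ and a union bound over at most $n^3$ pairs $(x,k)$ gives the simultaneous estimate.

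It remains to bound the variance from below. By \eqref{eqn:fronttail} there is a constant $v_2$ such that $M_x(k)\le\bar y+v_2n^{1/3}$ with probability at least $1/2$. By Theorem \ref{thm:main}, the variables $\chi_n(x,y)$ over $\eps'$-bulk pairs are tight, and all their limit laws are unbounded above. So for each fixed $v$, the probability $\pr{\chi_n(x,y)>v}$ is bounded away from $0$ for large $n$, uniformly over these pairs. Taking $y=\lceil\bar y+(v_2+1)n^{1/3}\rceil$, we find that $M_x(k)>\bar y+(v_2+1)n^{1/3}$ with probability at least $c$. Hence $\Var M_x(k)\ge c\,n^{2/3}$.
\qed

\end{document}
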